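\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\def\RR{\mathbb R}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cX{\mathcal X}
\def\La{\Lambda}\def\eps{\varepsilon}\def\dM{\partial M}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sing}{Sing}

\title{The chain stable flows on a manifold with boundary are the relatively hyperbolic ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed manifold, a $C^1$ flow is stable on its chain recurrent set exactly when this set is hyperbolic. The singular horseshoe of Labarca and Pacifico shows that this fails for flows tangent to the boundary of a manifold.

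We find the structure that replaces hyperbolicity, and we prove in every dimension that it is necessary and sufficient for the $C^1$ stability of the chain recurrent set. In particular every structurally stable flow carries it, which gives the form that the stability conjecture takes on manifolds with boundary. The eigenvalue condition of singular hyperbolicity is replaced by an inequality coupling each singularity with the basic sets that follow it in the boundary.
\end{abstract}

\section{Introduction}
\subsection{General setting and earlier results}

Many models have a constraint that no error in the parameters can break: for instance, a population that is absent stays absent. The phase space then has an invariant boundary, and stability should be tested only against perturbations that preserve it.

Let $M$ be a compact Riemannian manifold of dimension $d\geq2$, and let $\cX^1(M)$ be the space of $C^1$ vector fields tangent to $\dM$, with the $C^1$ topology. We write $\phi_t$ for the flow of $X$ and $\cR(X)$ for its chain recurrent set. A \emph{class} is a chain recurrence class, and a \emph{critical element} is a singularity or a periodic orbit.

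\begin{defi}
$X$ is \emph{chain stable} if for every $Y$ near $X$ there is a homeomorphism $\cR(X)\to\cR(Y)$ that sends oriented orbits to oriented orbits and $\cR(X)\cap\dM$ onto $\cR(Y)\cap\dM$.
\end{defi}

Replacing $\cR$ by $M$ defines structural stability, which implies chain stability. Replacing it by the nonwandering set defines $\Omega$-stability. The stability conjecture of Palis and Smale says that stability forces hyperbolicity. It was proved by Ma\~n\'e \cite{M2} for diffeomorphisms and by Hayashi for flows.

\begin{theo}[\cite{PS,H}]\label{t.closed}
If $\dM=\emptyset$, then $X$ is $\Omega$-stable if and only if it satisfies Axiom A and has no cycles.
\end{theo}

The same holds for chain stability. Indeed, generically the critical elements are dense in $\cR$ \cite{BC}, so $\Omega=\cR$ near a chain stable field. With a boundary the statement is false.

\begin{theo}[\cite{LP1}]
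The $3$-ball carries a structurally stable vector field, tangent to the boundary, with a singularity accumulated by periodic orbits.
\end{theo}

This example is the \emph{singular horseshoe}. To our knowledge, no characterization of stability on manifolds with boundary has been found since. The closest results are the following.
\begin{itemize}
\item Labarca and Pacifico \cite{LP2} treat the Morse--Smale case.
\item The singularity in \cite{LP1} satisfies an expanding condition on its eigenvalues. Under the opposite condition, Carrasco-Olivera, Morales and San Mart\'in \cite{CMS} prove stability for a one-dimensional model, within a restricted family of maps.
\item Singular and multisingular hyperbolicity \cite{MPP,BdL,CLYZ} describe robust phenomena on closed manifolds. They do not imply stability, as the Lorenz attractor shows.
\end{itemize}

\subsection{Relative hyperbolicity}

Fix a collar $\dM\times[0,1)$ with second coordinate $\rho$. The function $a=X\rho/\rho$ extends continuously to $\dM$. For an invariant probability $\nu$ on $\dM$, the number $a(\nu)=\int a\,d\nu$ is the Lyapunov exponent normal to the boundary.

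We call $X$ \emph{tame} if $X|_{\dM}$ satisfies Axiom A without cycles, and $a(\nu)\neq0$ for every invariant probability carried by one of its basic sets. We call these basic sets \emph{pieces}. A piece is \emph{positive} or \emph{negative} according to the sign of $a(\nu)$. It is \emph{singular} if it is a singularity, and \emph{regular} otherwise. For distinct pieces we write $\La<\La'$ if a finite sequence of boundary orbits leads from $\La$ to $\La'$.

The \emph{index} of a regular piece, a periodic orbit or a nonsingular ergodic measure is its number of negative exponents in $M$. The index of a singular piece is its stable dimension \emph{inside $\dM$}. We write $\lambda^u$ for the smallest positive exponent in $M$.

A class of a tame field is a piece, or lies in the interior, or meets both the interior and the boundary. In the last case we call it \emph{mixed}.

\begin{defi}
A tame field $X$ is \emph{relatively hyperbolic} if its interior classes are hyperbolic and, for each mixed class $C$, there is $k$ such that:
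\begin{itemize}
\item[(H1)] The linear Poincar\'e flow over $C\setminus\Sing(X)$ has a dominated splitting $\cN^s\oplus\cN^u$ with $\dim\cN^s=k$. Every nonsingular ergodic measure on $C$ is hyperbolic of index $k$.
\item[(H2)] The singularities of $C$ lie in $\dM$, and all the pieces of $C$ have index $k$. If $\La<\La'$ are in $C$, then one of the following holds:
\begin{itemize}
\item $\La'$ is regular positive, and $\La$ is regular positive or singular negative;
\item $\La$ is regular negative, and $\La'$ is regular negative or singular positive.
\end{itemize}
\item[(H3)] If $\sigma<\La$ are in $C$ and $\sigma$ is singular, then every ergodic measure $\nu$ on $\La$ satisfies
$$\frac{\lambda^u(\sigma)}{|a(\sigma)|}+\frac{\lambda^u(\nu)}{a(\nu)}>1.$$
The same holds for $-X$.
\end{itemize}
\end{defi}

An orbit passing close to $\sigma$ is pushed towards the boundary, and needs a long stay near $\La$ to come back. Condition (H3) says that the expansion gained during this stay makes up for any contraction at $\sigma$.

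\subsection{Stable flows}

Our main result is the following.

\begin{theo}\label{t.main}
A vector field $X\in\cX^1(M)$ is chain stable if and only if it is relatively hyperbolic. In that case the critical elements are dense in $\cR(X)$, the field is $\Omega$-stable, and the equivalences can be chosen close to the identity.
\end{theo}

\begin{coro}\label{c.1}
Every structurally stable $X\in\cX^1(M)$ is relatively hyperbolic.
\end{coro}

\begin{coro}\label{c.2}
If $d=3$, a field is chain stable if and only if it is tame, its interior classes are hyperbolic, and its mixed classes satisfy (H1) and (H2).
\end{coro}

Thus the inequality $\lambda^u(\sigma)>|a(\sigma)|$, assumed in \cite{LP1} and required by singular hyperbolicity, does not appear. We do not study the conditions outside $\cR(X)$ that would give a converse to Corollary \ref{c.1}, nor whether $\Omega$-stability alone implies chain stability.

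Some of our tools have known origins. The rescaling of the Poincar\'e flow by the speed near selected singularities, and its verification on ergodic measures, come from Bonatti and da Luz \cite{BdL} and da Luz \cite{dL}. Our second weight, a power of $\rho$, is an analogue of the orbifold metrics of one-dimensional dynamics. Indices are compared along a cycle as in \cite{ABCDW}.

\section{Basic definitions and preliminaries}

\subsection{Extended linear Poincar\'e flow}

For a line $L\subset T_xM$ put $\cN_L=T_xM/L$. The tangent flow induces a flow on the projective bundle $\PP M$ and a linear cocycle $\psi_t$ on $\cN$ \cite{LGW}. We identify a regular point $x$ with the line $\RR X(x)$; there $\psi_t$ is the linear Poincar\'e flow. An invariant splitting $E\oplus F$ is \emph{dominated} if $\|\psi_t|_E\|/m(\psi_t|_F)$ decays exponentially and uniformly, where $m$ is the conorm. Such a splitting is determined by its dimensions and extends to the closure in $\PP M$.

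For an invariant probability $\mu$ on $\PP M$, let $\lambda_1(\mu)\leq\dots\leq\lambda_{d-1}(\mu)$ be the integrals of the ordered exponents of $\psi_t$, and let $\chi(\mu)$ be the integral of the exponent of $L$. These numbers are affine in $\mu$.

Let $\sigma$ be a singularity with exponents $\chi_1\leq\dots\leq\chi_d$. If $\nu$ is ergodic over $\sigma$, its exponents are the $\chi_i$ with one copy of $\chi(\nu)$ removed. Hence
\begin{equation}\label{e.inter}
\chi_i\leq\lambda_i(\nu)\leq\chi_{i+1}.
\end{equation}

\begin{lemm}\label{l.conormal}
Let $K$ be a compact invariant set of lines tangent to $\dM$, with a dominated splitting $E\oplus F$. The set $K_F$ where $F$ is tangent to $\dM$ is an attractor in $K$, and the set $K_E$ where $E$ is tangent to $\dM$ is the dual repeller. For an ergodic $\nu$, the number $a(\nu)$ is an exponent of $E$ if $\nu(K_F)=1$, and of $F$ if $\nu(K_E)=1$.
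\end{lemm}

\begin{proof}
The form $d\rho$ spans an invariant line of covectors on $\cN$. By domination, the ratio $\|d\rho|_F\|/\|d\rho|_E\|\in[0,\infty]$ decays exponentially along orbits. This gives the first assertion. On $K_F$ the quotient $E/\ker(d\rho|_E)$ is the normal line of $\dM$, and similarly on $K_E$.
\end{proof}

\subsection{Some classical theorems}

\begin{itemize}
\item[(T1)] \emph{Connecting and closing lemmas} \cite{H,WX,PR}. Let $z$ be a noncritical point and $\cV$ a neighborhood of $Y$. There is a compact orbit arc starting at $z$ such that each neighborhood $W$ of the arc contains a neighborhood $W'$ of $z$ with this property. If $p,q\notin W$, and the forward orbit of $p$ and the backward orbit of $q$ meet $W'$, then some $Z\in\cV$, equal to $Y$ outside $W$, has an orbit from $p$ to $q$. Also, a regular nonwandering point is a limit of periodic points of fields tending to $Y$.

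\item[(T2)] \emph{Connecting lemma for pseudo-orbits} \cite{BC}. Suppose that the critical elements are hyperbolic, and that arbitrarily fine pseudo-orbits join $x$ to $y$ inside a compact set $K$. Then arbitrarily small perturbations supported near $K$ have orbits going from arbitrarily near $x$ to arbitrarily near $y$.

\item[(T3)] \emph{Ergodic closing lemma} \cite{M1,W}. A nonsingular ergodic measure of $Y$ is a limit of periodic measures of fields tending to $Y$.

\item[(T4)] \emph{Star estimates} \cite{F,L}. Suppose that all fields near $X$ have countably many critical elements. Then these are hyperbolic. Moreover there are $\eta,T>0$ such that, for all fields near $X$, the periodic orbits of period at least $T$ have uniformly dominated hyperbolic splittings $E\oplus F$, and their measures $\mu$ satisfy
\begin{equation}\label{e.liao}
\int\log\|\psi_T|_E\|\,d\mu\leq-\eta T,\qquad \int\log m(\psi_T|_F)\,d\mu\geq\eta T.
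\end{equation}

\item[(T5)] \emph{Liao's closing of hyperbolic measures} (\cite[proof of Theorem 5.6]{SGW}; see \cite[Proposition 4]{LMM}). Let $\mu$ be a nonsingular hyperbolic ergodic measure whose stable and unstable bundles in $\cN$ form a dominated splitting. Then its class contains a periodic orbit of the same index.
\end{itemize}

These results are published for closed manifolds. The perturbations in their proofs are supported in thin tubes around compact arcs of the orbits concerned; for (T3), around one arc through a typical point. They therefore apply to \emph{interior} points, orbits, compact sets and measures, and we use them only there.

\emph{Generic} means in a residual set. A small perturbation of $Y|_{\dM}$ extends to a small perturbation of $Y$. So the Kupka--Smale argument, applied in $\dM$ and then in the interior, shows that a generic field has hyperbolic critical elements, boundary connections that are transverse in $\dM$, and interior connections that are transverse in $M$.

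We also use that $\cR(Y)$ varies upper semicontinuously, and that the flow restricted to it is chain recurrent \cite{Co}.

\subsection{The flow near the boundary}

Let $Y$ be tame; this is an open condition. Its pieces are hyperbolic and locally maximal in $M$. The unstable set of a negative piece and the stable set of a positive piece lie in $\dM$. We use two standard facts.

\begin{itemize}
\item[(B1)] Let boundary orbits $z_1,\dots,z_m$ join successively the pieces $\La_0<\dots<\La_m$, and let $P\subset\La_0$, $Q\subset\La_m$ be critical elements. An arbitrarily small perturbation creates a boundary orbit from $P$ to $Q$ that passes close to a prescribed point of the $z_i$ or the $\La_i$. If $P$ is singular, the new orbit can leave $P$ along any prescribed orbit close enough to $z_1$. To see this, use shadowing in each $\La_i$ and make one small jump near a point of each $z_i$.

\item[(B2)] A fine pseudo-orbit in a thin collar projects to a fine pseudo-orbit of $\dM$. Hence, if it goes from near $\La$ to near $\La'$, then $\La\leq\La'$. Likewise, a half orbit that stays in the collar eventually stays in a small neighborhood of one piece.
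\end{itemize}

Suppose that a mixed class $C$ satisfies (H2). Then $C\cap\dM$ is the disjoint union of two compact invariant sets. The first, $B^u$, consists of the singular negative pieces, the regular positive pieces and the orbits between them. The second, $B^s$, is the corresponding set for $-Y$.

The singularities of $B^u$ are repellers in $B^u$, and all its other ergodic measures have $a(\nu)>0$. Therefore, for some $c,\kappa>0$,
\begin{equation}\label{e.rho}
\rho(\phi_tx)\geq ce^{\kappa t}\rho(x)
\end{equation}
along segments that stay near $B^u$ and outside a fixed neighborhood of the singularities. This also holds for fields near $Y$.

\begin{lemm}\label{l.gap}
Assume (H1) and (H2). Then $\cN^s$ is tangent to $\dM$ at the regular points of $B^u$. At a negative singularity $\sigma\in C$ one has $\chi_k<\chi_{k+1}=a(\sigma)$, which gives a splitting $E^{ss}\oplus E^c\oplus E^u$ with $\dim E^{ss}=k$ and $\dim E^c=1$. The set $C$ and its flow directions are tangent at $\sigma$ to $E^{cu}=E^c\oplus E^u$. At the limit directions $L$ one has $\cN^s=E^{ss}$ and $\cN^u=E^{cu}/L$.
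\end{lemm}

\begin{proof}
Apply Lemma \ref{l.conormal} with $E=\cN^s$. The regular positive pieces lie in the repeller $K_E$. So does every regular orbit of $B^u$, since it converges to one of them, and so do its backward limit directions.

Some such orbit comes from $\sigma$. Hence there is an ergodic measure in $\PP E^u$ for which $\cN^s$ has exponents $\chi_1,\dots,\chi_k$ and $a(\sigma)$ is an exponent of $\cN^u$. As $\sigma$ has $k+1$ negative exponents, $\chi_k<\chi_{k+1}=a(\sigma)$.

Thus $W^{ss}(\sigma)=W^s(\sigma)\cap\dM$, which meets $C$ only at $\sigma$ by (H2). If points of $C$ approached $\sigma$ outside a cone around $E^{cu}$, their backward orbits would accumulate on $W^{ss}(\sigma)\setminus\{\sigma\}$. This proves the tangency. The last assertion follows from the uniqueness of dominated splittings.
\end{proof}

\section{Connecting orbits along the boundary}

No perturbation can join an interior point to the boundary, so (T2) fails for pseudo-orbits that visit $\dM$. This section gives a substitute.

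\begin{lemm}\label{l.pass}
Let $P,Q\subset\dM$ be hyperbolic critical elements of $Y$ with $a(P)<0<a(Q)$, and let $z$ be a boundary orbit from $P$ to $Q$. Let $x\in W^s(P)$ and $y\in W^u(Q)$ be interior points. Then there are $Y_n\to Y$ and interior segments of $Y_n$ that follow, in order and more and more closely, the forward orbit of $x$, then $P$, $z$, $Q$, and the backward orbit of $y$. Their empirical measures on $M$ converge to
$$t\mu_P+(1-t)\mu_Q,\qquad\text{where }\ t\,a(P)+(1-t)\,a(Q)=0.$$
\end{lemm}

\begin{proof}
By a diagonal argument we may replace the normal component of $Y$ by a nearby smooth one, moving $x$ and $y$ slightly. The boundary flow is unchanged, and $a$ becomes smooth.

Fix $z_0\in z$. The inclination lemma gives interior segments from points tending to $x$ to points tending to $z_0$, with lengths forming an unbounded set with bounded gaps. Their distance to $P$ decays exponentially away from their ends. Thus $\log\rho$ at the final point equals $a(P)$ times the length, up to a bounded error. The same argument, run backwards from $y$, applies at $Q$. We can therefore pair incoming and outgoing segments so that their values of $\log\rho$ near $z_0$ differ by a bounded amount.

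Fix a large $l$. Prolong the incoming segment so that both follow the arc $\phi_{[0,l]}(z_0)$. Along this arc interpolate between them, using the coordinates of $\dM$ and $\log\rho$. The resulting curve fails to be an orbit by a vector $V+\beta\rho\,\partial_\rho$. Here $V$ is tangent to the levels of $\rho$ and tends to $0$ in $C^1$, while $\beta=O(1/l)+o(1)$ has bounded derivative.

Extend $V$ and $\beta$ to a fixed thin tube around the arc, which the rest of the segments avoid. Cut off the second term at a small height $\delta$. The perturbation is tangent to $\dM$ and has $C^1$ size $O(1/l)+O_l(\delta)+o(1)$. Choose $l$, then $\delta$, then the segments.

Finally, the integral of $a$ along the part in the collar is bounded, which determines $t$.
\end{proof}

A piece of a mixed class $C$ is an \emph{entry} if its stable set contains an interior point of $C$, and an \emph{exit} if its unstable set does. Entries are negative and exits are positive.

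\begin{prop}\label{p.connect}
Let $Y$ be a generic tame field, and let $C$ be a class that is neither a piece nor a critical element.
\begin{enumerate}
\item Each piece $\La\subset C$ satisfies $\La_-\leq\La\leq\La_+$ for an entry $\La_-$ and an exit $\La_+$.
\item Each interior point of $C$ is a limit of interior periodic orbits of $Y$.
\item Let $A,B\subset C$ be critical elements, with $A$ interior or in an exit, and $B$ interior or in an entry. An arbitrarily small perturbation creates an interior orbit from $A$ to $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a thin collar $\{\rho\leq\rho_1\}$. Let $\cG$ be the set of pairs $(x,y)$ on $\{\rho=\rho_1\}$ such that the forward orbit of $x$ and the backward orbit of $y$ stay in the collar and converge to pieces $\La_-$ and $\La_+$ with $\La_-<\La_+$. By (B2), $\cG$ is compact.

Consider finer and finer pseudo-orbits in the collar, with ends on $\{\rho=\rho_1\}$ and minimal height tending to $0$. The times they take to descend and to come back tend to infinity. By (B2), their pairs of ends accumulate only on $\cG$, and any piece on which they accumulate lies between the corresponding $\La_-$ and $\La_+$. Applied to closed pseudo-orbits through $\La$ and an interior point of $C$, this proves item 1.

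For interior points, write $x\prec y$ if there are orbit segments going from arbitrarily near $x$ to arbitrarily near $y$. This relation is closed. Since $Y$ is generic, it holds as soon as such segments exist for fields tending to $Y$. By (T1) it is then transitive, as in \cite{A}; a critical intermediate point is replaced by points of its stable and unstable manifolds.

Every pair of $\cG$ satisfies $x\prec y$. Indeed, choose critical elements $P\subset\La_-$ and $Q\subset\La_+$. Then $W^s(P)$ accumulates on $x$ and $W^u(Q)$ on $y$, and we apply (B1) and Lemma \ref{l.pass}.

Now let $y$ be chain attainable from $x$, both being interior. We may assume that they lie outside the collar. Fix a small $\delta$. In a fine pseudo-orbit from $x$ to $y$, each excursion in the collar that goes below height $\delta$ has its ends near a pair of $\cG$. Label it by the piece $\La_-$ of that pair. Delete everything from the beginning of the first such excursion to the end of the last one with the same label, and repeat with the remainder.

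The number of deletions is at most the number of pieces. The two ends of each deletion are near a pair of $\cG$, and the remaining parts stay above height $\delta$. Let the jumps tend to $0$, apply (T2) to these parts, and then let $\delta\to0$. We obtain a finite sequence of relations $\prec$ leading from $x$ to $y$. Hence $x\prec y$.

In particular the interior points of $C$ are nonwandering. Item 2 follows from the closing lemma and genericity.

For item 3, choose noncritical interior points $x,y\in C$ in the closures of $W^u(A)$ and $W^s(B)$. We have $x\prec y$. By (T1) at $x$ and genericity, $y\in\overline{W^u(A)}$. Now apply (T1) at $y$.
\end{proof}

\section{Analysis of the closed orbits of a stable flow}\label{s.nec}

In this section we prove that a chain stable field $X$ is relatively hyperbolic. Let $\cU$ be a small open neighborhood of $X$, so that all its fields are equivalent on their chain recurrent sets.

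\subsection{The boundary pieces}

\begin{lemm}
Every $Y\in\cU$ is tame, and its critical elements are hyperbolic.
\end{lemm}

\begin{proof}
The set $\cR(Y|_{\dM})$ is the chain recurrent set of the flow restricted to $\cR(Y)\cap\dM$. So $Y|_{\dM}$ is chain stable, and Theorem \ref{t.closed} applies to it. Every field of $\cU$ is equivalent to a generic one, and so has countably many critical elements. By (T4) the interior ones are hyperbolic.

Suppose that a piece carries a measure with $a(\nu)=0$. By \cite{S} it contains critical elements $Q$ with $|a(Q)|$ arbitrarily small. Choose a smooth function $f$ on $\dM$ with $a-Yf$ uniformly small on $Q$, and extend it independently of $\rho$. The $C^1$ function $G=Y\rho-\rho\,Yf$ vanishes on $\dM$ and has small differential along $Q$. Subtracting $G\,\partial_\rho$, cut off near $Q$, is thus a small perturbation.

For the new field, $\rho e^{-f}$ is a first integral near $Q$. As $Q$ is hyperbolic in $\dM$, it persists in every nearby level. This gives uncountably many critical elements, a contradiction.
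\end{proof}

Let $Y_n\to Y\in\cU$, and let $\gamma_n$ be interior periodic orbits of $Y_n$ of index $j$, with periods tending to infinity. Suppose that in $\PP M$ they converge to a set $K$, and their measures to $\mu$. We call $(K,\mu)$ a \emph{periodic limit of index $j$}. It lies over one class of $Y$. By (T4) it has a dominated splitting $E\oplus F$, with $\dim E=j$ and uniform constants, that satisfies \eqref{e.liao}. In particular
\begin{equation}\label{e.gap}
\lambda_j(\mu)\leq-\eta,\qquad\lambda_{j+1}(\mu)\geq\eta,
\end{equation}
a condition on a trivial bundle being omitted. We obtain periodic limits along heteroclinic cycles by closing the segments of Lemma \ref{l.pass} with small jumps in fixed interior flow boxes.

Call \emph{nodes} the pieces and the interior singularities. They are finite in number and have continuations. An equivalence sends nodes to nodes.

\begin{lemm}\label{l.count}
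Let $Y\in\cU$ be generic and let $A,B$ be nodes in one class. Suppose that arbitrarily small perturbations have a regular interior orbit from a critical element of $A$ to one of $B$. Then $Y$ has such an orbit, and the two critical elements can be prescribed. For $A\neq B$ the same holds for boundary orbits.
\end{lemm}

\begin{proof}
Consider the ordered pairs of nodes that lie in one class and are joined in this way. Their number is invariant under equivalence, hence constant on $\cU$.

Lying in one class is a closed condition on the field, so it is locally constant near a generic $Y$. The connections of $Y$ are transverse, so they persist. Hence no pair disappears near $Y$, and therefore none appears. The critical elements can be changed by the inclination lemma.
\end{proof}

\begin{lemm}\label{l.H2}
For every $Y\in\cU$, each interior singularity is a class, and each mixed class satisfies (H2).
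\end{lemm}

\begin{proof}
Assume first that $Y$ is generic. By Proposition \ref{p.connect} and Lemma \ref{l.count}, an interior singularity in a larger class would have a homoclinic orbit. Such an orbit cannot be transverse.

Let $C$ be mixed. For the same reasons and by (B1), $Y$ has transverse interior connections from every exit to every entry, and transverse boundary connections for all pairs $\La<\La'$ in $C$.

Every negative piece $\La\subset C$ is an entry. Indeed, let $\La_-<\La$ be an entry and let $P\to P'$ be a boundary connection between them. It is also transverse in $M$, because $W^s(P')$ is transverse to $\dM$. By the inclination lemma, interior discs in the unstable set of an exit accumulate on $W^u(P)$, and so they cut $W^s(P')$. Likewise every positive piece is an exit.

Let $w$ denote the number of negative exponents inside $\dM$. It equals the index, except on regular negative pieces, where it is one less. Counting dimensions along the connections gives
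\begin{align}
&w(\La)\leq w(\La')\ \text{ if }\La<\La',\text{ strictly if $\La'$ is singular},\label{e.w}\\
&\ind\La_+\leq\ind\La_-\ \text{ if $\La_+$ is positive and $\La_-$ is negative}.\label{e.ind}
\end{align}

\emph{Claim. If $\La_-$ is negative, $\La_+$ is positive and $\La_-<\La_+$, then exactly one of them is singular.}

By \eqref{e.w} and \eqref{e.ind} they are not both singular. Suppose that both are regular. There is a cycle $P\to Q\to P$ with periodic orbits $P\subset\La_-$ and $Q\subset\La_+$. Lemma \ref{l.pass} gives a periodic limit on it, of some index $j$, with $\int a\,d\mu=0$. Apply Lemma \ref{l.conormal} to its boundary part.
\begin{itemize}
\item If $P$ and $Q$ lie in $K_F$, then $\lambda_j(\mu)\geq\int a\,d\mu=0$, against \eqref{e.gap}.
\item If they lie in $K_E$, then $\lambda_{j+1}(\mu)\leq0$, against \eqref{e.gap}.
\item Otherwise $P\subset K_E$ and $Q\subset K_F$. At $P$ the bundle $F$ has the negative exponent $a(P)$, so $E$ is contracted and $w(P)\geq j$. At $Q$ the bundle $F$ is expanded, so $w(Q)\leq j-1$. This contradicts \eqref{e.w}.
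\end{itemize}
The claim is proved.

By the claim and \eqref{e.w}, such a pair satisfies $\ind\La_-\leq\ind\La_+$. Every piece of $C$ belongs to such a pair. With \eqref{e.ind}, all the pieces therefore have the same index $k$.

Let $\La<\La'$. If $\La$ is not regular negative, then $w(\La)=k$, and $\La'$ is regular positive by \eqref{e.w}. In this case $\La$ is not singular positive: a regular negative piece would precede it, and hence $\La'$, against the claim. If $\La$ is regular negative, the claim shows in the same way that $\La'$ is neither regular positive nor singular negative. This is (H2).

Now let $Y\in\cU$ be arbitrary. The assertion on interior singularities is invariant under equivalence. Consider the two relations on pieces ``in one class'' and ``in one class and $\La<\La'$''. Each is closed in $Y$ and has a constant number of pairs, so each is locally constant. Signs and indices are locally constant too, and a class is mixed exactly when it contains at least two pieces. Thus (H2) passes from nearby generic fields to $Y$.
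\end{proof}

\subsection{The index of the periodic orbits}

\begin{lemm}\label{l.limit}
Let $(K,\mu)$ be a periodic limit over a mixed class whose pieces have index $k$. If the interior ergodic components of $\mu$ are hyperbolic of index $k$, then the index $j$ of the limit is $k$.
\end{lemm}

\begin{proof}
Reversing time if necessary, suppose that $j>k$. By \eqref{e.inter}, every ergodic component has at most $k+1$ nonpositive exponents. Hence $j=k+1$ and $\lambda_{k+1}(\mu)<0$. The components that are not over $B^u$ have $\lambda_{k+1}>0$.

The part of $\gamma_n$ near $B^u$ and below a small height $\delta$ consists of arcs with both ends at that height. So the integral of $Y_n\rho/\rho$ over it vanishes. Letting $n\to\infty$ and then $\delta\to0$, we get $\int_{B^u}a\,d\mu=0$. To reach a contradiction it is thus enough to show that $\lambda_{k+1}(\nu)\geq a(\nu)$ for the components $\nu$ over $B^u$.

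Over a negative singularity $\sigma$ this follows from \eqref{e.inter}, since $\chi_{k+1}$ is the largest negative exponent. For the other components we show that they lie in $K_F$, and conclude by Lemma \ref{l.conormal}.

At the lines $L\in K\cap\PP E^u(\sigma)$, uniqueness of dominated splittings gives $F=E^u(\sigma)/L$. These lines lie in the attractor $K_F$, and hence so do the regular points of $K$ in $W^u(\sigma)$.

Let $q\in K$ lie in a regular positive piece, and follow $\gamma_n$ backwards from points tending to $q$. By \eqref{e.rho} these segments remain at heights tending to $0$ until they reach a fixed neighborhood of a negative singularity $\sigma$. They do reach one, because $\gamma_n$ is periodic. So $q$ is chain attainable, within the boundary part of $K$ and away from the singularities, from a point of $W^u(\sigma)$. Therefore $q\in K_F$.
\end{proof}

\begin{lemm}\label{l.same}
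For $Y\in\cU$, the interior periodic orbits of a class have the same index. In a mixed class it is the index $k$ of the pieces.
\end{lemm}

\begin{proof}
Let $p,q$ be interior periodic orbits. We consider cycles of two kinds: $p\to q\to p$, and $p\to P\to Q\to p$ where $P\to Q$ is a boundary connection.

Suppose that a field of $\cU$ has such a cycle. Varying the time spent near $p$, we get periodic limits with measures $\tau\mu_p+(1-\tau)\mu_0$ for all $\tau\in[0,1]$. Here $\mu_0$ is either $\mu_q$, or a fixed limit in $\PP M$ of the measures of Lemma \ref{l.pass}. Each $\lambda_i$ is affine in $\tau$ and, by \eqref{e.gap}, never vanishes. So the index does not depend on $\tau$. Thus $\ind p=\ind q$ for the first kind, and $\ind p=k$ for the second by Lemma \ref{l.limit}.

It remains to find these cycles for all $p,q$ in a class. Their existence is invariant under equivalence, so we may assume that $Y$ is generic.

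Say $\ind p\leq\ind q$. By Proposition \ref{p.connect}, a small perturbation creates a connection $p\to q$, and the dimensions allow us to make it transverse. By genericity $Y$ already has one. It survives the perturbation that creates $q\to p$. So the indices agree, and by symmetry $Y$ also has a connection $q\to p$.

For the second kind, fix a transverse boundary connection $P\to Q$ from an entry to an exit. One can make $p\to P$ transverse if $\ind p\leq k$, and $Q\to p$ if $\ind p\geq k$. The same argument applies.
\end{proof}

\begin{lemm}\label{l.H1}
For $Y\in\cU$, the critical elements are dense in $\cR(Y)$, the interior classes are hyperbolic, and the mixed classes satisfy (H1).
\end{lemm}

\begin{proof}
Let $C$ be a class that is neither a piece nor a critical element. We first show that each of its points is a limit of interior periodic orbits. Again we may assume for this that $Y$ is generic, and Proposition \ref{p.connect} treats the interior points. Given a boundary point, (B1) creates a connection $P\to Q$ from an entry to an exit that passes near it. The interior connection $Q\to P$ persists. Lemma \ref{l.pass} and genericity give the assertion.

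By (T3) and (T4), an interior ergodic measure on $C$ is hyperbolic with a dominated splitting. By (T5) and Lemma \ref{l.same}, all these measures have one index $k$, which is that of the pieces when $C$ is mixed. So every periodic limit over $C$ has index $k$: by Lemma \ref{l.limit} if $C$ is mixed, and directly by \eqref{e.gap} otherwise.

Each regular point of $C$ lies in a periodic limit or on an interior periodic orbit, and only finitely many of these have period less than $T$. This gives a dominated splitting with $\dim\cN^s=k$ over $C\setminus\Sing(Y)$. If $C$ is interior, it is compact and nonsingular and all its ergodic measures are hyperbolic of index $k$. It is therefore hyperbolic.
\end{proof}

\subsection{The inequality between exponents}

\begin{lemm}\label{l.H3}
The mixed classes of $X$ satisfy (H3).
\end{lemm}

\begin{proof}
Let $\sigma<\La$ be as in (H3), and let $Q\subset\La$ be a periodic orbit. A generic field near $X$ has a transverse interior connection $Q\to\sigma$. By (B1), perturb it to get a boundary connection $\sigma\to Q$ outside the strong unstable manifold of $\sigma$. This connection is tangent at $\sigma$ to the space $E^u_1$ of exponent $\lambda^u(\sigma)$.

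Lemma \ref{l.pass} gives a periodic limit $(K,\mu)$ along the cycle. It has mass $t$ over $\sigma$, where $t|a(\sigma)|=(1-t)a(Q)$, and index $k$ by Lemma \ref{l.limit}.

Cones around $E^s\oplus E^u_1$ are backward invariant near $\sigma$, and contain the flow direction when the orbits leave. So each ergodic component $\nu$ over $\sigma$ lives in $\PP E^s$ or in $\PP E^u_1$. In both cases Lemma \ref{l.gap} gives
$$\lambda_{k+1}(\nu)+\chi(\nu)\leq a(\sigma)+\lambda^u(\sigma).$$
The exponent $\chi$ vanishes on periodic measures and their limits, so its total over $\sigma$ is zero. Put $g=\frac1T\log m(\psi_T|_{\cN^u})$. From \eqref{e.liao},
$$\eta\leq t\big(a(\sigma)+\lambda^u(\sigma)\big)+(1-t)\int g\,d\mu_Q.$$
Dividing by $1-t$, we obtain
$$\int g\,d\mu_Q\geq a(Q)\Big(1-\frac{\lambda^u(\sigma)}{|a(\sigma)|}\Big)+\eta.$$
By continuity this holds for $X$. It extends to every invariant $\nu$ on $\La$, since periodic measures are dense \cite{S}. Finally $\lambda^u(\nu)\geq\int g\,d\nu$. The argument for $-X$ is the same.
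\end{proof}

\section{Analysis of the singularities}

From now on $X$ is relatively hyperbolic and $C$ is a mixed class. Conjugating by diffeomorphisms close to the identity, we assume that the fields near $X$ have the same singularities as $X$ near $C$. Every statement also has a version for $-X$.

\subsection{Reparametrizing cocycles}

Let $v$ be a continuous function on $M$, equal to $\|X\|$ near the negative singularities of $C$ and positive elsewhere.

\begin{lemm}\label{l.weight}
There are numbers $\theta_\sigma\in(0,1)$ with $\theta_\sigma>1-\lambda^u(\sigma)/|a(\sigma)|$, one for each negative singularity of $C$, and continuous functions $g_Y$ on $M$, depending continuously on $Y$ near $X$, such that:
\begin{enumerate}
\item $g_Y=-\theta_\sigma Y\rho/\rho$ near a negative $\sigma\in C$, and $g_Y=0$ near a positive one;
\item the integral of $g_Y$ is bounded above on the segments of $Y$ that end in a given compact subset of the interior;
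\item for some $c,\lambda>0$, all regular $x\in C$ and all $t\geq0$,
$$\frac{v(\phi_tx)}{v(x)}\exp\Big(\int_0^tg_X(\phi_sx)\,ds\Big)\,m(\psi_t|_{\cN^u(x)})\geq ce^{\lambda t}.$$
\end{enumerate}
\end{lemm}

\begin{proof}
The bottom exponent of $\cN^u$ is lower semicontinuous in the measure. By (H3) and compactness, we can thus choose $\theta_\sigma$ so that $\lambda^u(\nu)>\theta_\sigma a(\nu)$ on all the pieces of $C$ that follow $\sigma$.

The points that are chain attainable in $\dM$ from a given set of pieces form an attractor. Take a smooth Lyapunov function for it, and flatten it near the attractor and the dual repeller. Adding such functions, we get a smooth $\theta\colon\dM\to[0,1)$ that equals $\max\{\theta_\sigma:\sigma\leq\La\}$ near each piece $\La$, an empty maximum being $0$. Extended independently of $\rho$, it satisfies $Y\theta\geq0$ in a thin collar for all $Y$ near $X$. By (H2), $\theta$ vanishes near the pieces of $B^s$.

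Let $\ell\leq0$ be a smooth function on the interior, equal to $\log\rho$ near $\dM$ and to $0$ outside that collar. For a constant $N$ put
$$g_Y=-\theta\,Y\ell+\min(|\ell|,N)\,Y\theta.$$
Item 1 is clear. In the interior $g_Y\leq Y(-\theta\ell)$, which gives item 2.

The ratio of the values of $v$ extends continuously to the closure $\widehat C$ of $C\setminus\Sing(X)$ in $\PP M$. Over a negative singularity it becomes $\|D\phi_t|_L\|$, as in \cite{BdL,dL}. We compute the bottom exponent of the cocycle in item 3 for an ergodic measure $\nu$ on $\widehat C$.
\begin{itemize}
\item Over a negative $\sigma$ it is at least $a(\sigma)+\lambda^u(\sigma)-\theta_\sigma a(\sigma)>0$, by Lemma \ref{l.gap}.
\item Over a positive $\sigma$ it is positive, since there $\cN^u$ is the strong unstable space.
\item On a regular piece it is $\lambda^u(\nu)-\theta a(\nu)>0$.
\item In the interior it is $\lambda^u(\nu)+\int g_X\,d\nu$. As $N\to\infty$ the integral increases to $\int X(-\theta\ell)\,d\nu$. The integrand is bounded below, so this is $0$ by recurrence and the ergodic theorem.
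\end{itemize}
On the compact space of invariant measures, the averaged exponent is lower semicontinuous, nondecreasing in $N$, and eventually positive at each measure. So one $N$ makes it positive for all measures, and the cocycle is uniformly expanding.
\end{proof}

\subsection{Crossing a singularity}

Let $\sigma\in C$ be negative. Fix $\theta'\in(0,\theta_\sigma)$ with $\theta'>1-\lambda^u(\sigma)/|a(\sigma)|$. Choose coordinates $(s,\rho,u)$ in which $DX(\sigma)$ is block diagonal along $E^{ss}\oplus E^c\oplus E^u$, with Euclidean norms adapted to the exponents up to a small error. Put
$$\zeta=(\rho,u),\qquad\Phi=|u|^2-\rho^2,\qquad\cC_b=\{|s|\leq b|\zeta|\}.$$

We take $b$ large, then $r$ small, then $Y$ close to $X$. On the half ball of radius $10r$, the error $\|DY-DX(\sigma)\|$ is then as small as we wish compared with $1/b$. There the difference of two solutions solves a linear equation with matrix close to $DX(\sigma)$. Hence its ratio $|s|/|\zeta|$ decreases exponentially while it lies in $[1/b,b]$, and $|s|$ decreases exponentially while the difference is outside $\cC_{1/b}$. In the cone $\cC_1$ we have $Y\Phi\geq\kappa|\zeta|^2$ for some $\kappa>0$.

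A \emph{crossing} is an orbit segment $p$ in $\{|s|\leq|\zeta|\leq3r\}$ that goes from $\Sigma^{in}=\{\Phi=-r^2\}$ to $\Sigma^{out}=\{\Phi=r^2\}$. Let $T_p$ be its duration and $\rho_p$ its final height. For two crossings, $\Delta^{in}$ and $\Delta^{out}$ are the differences of their initial and final points.

\begin{lemm}\label{l.cross}
There are $c,\kappa>0$ such that, for sufficiently long crossings $p,q$ of $Y$:
\begin{enumerate}
\item if $\Delta^{out}\notin\cC_{1/b}$, then $\Delta^{in}\notin\cC_{\sqrt b}$ and $|\Delta^{in}|\geq ce^{\kappa T_p}|\Delta^{out}|$;
\item if both start with $|s|\leq r/2$ and $\Delta^{in}\in\cC_{b^{1/4}}$, then $\Delta^{out}\in\cC_{1/b}$ and $|\Delta^{out}|\geq c\,\rho_p^{\theta'}|\Delta^{in}|$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Say $\tau=T_q-T_p\geq0$, and put $\xi(t)=q(t+\tau)-p(t)$. Then $\xi(T_p)=\Delta^{out}$. Going backwards, we get $\xi(0)\notin\cC_b$ and $|\xi(0)|\geq ce^{\kappa T_p}|\Delta^{out}|$.

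We have $\Phi(q(\tau))+r^2\leq6r|\xi_\zeta(0)|\ll r^2$, and $\Phi$ grows at a rate of order $r^2$ near $\Sigma^{in}$. Hence $\tau$ is bounded and $|q(\tau)-q(0)|\leq C_0|\xi_\zeta(0)|$, with $C_0$ independent of $b$ and $r$. So $\Delta^{in}$ differs from $\xi(0)$ by at most $C_0|\xi_s(0)|/b$. This proves item 1. As $\tau$ is bounded, the order of $p$ and $q$ does not matter.

2. The cone statement follows from item 1. Long crossings start near $W^s_{loc}(\sigma)$, hence with $|u|\ll r/b$. Both initial points therefore lie on a disc $D\subset\Sigma^{in}\cap\cC_1$ on which $s$ is an affine function of $u\in\{|u|\leq r/b\}$, with slope at most $2b^{1/4}$.

Let $\Pi$ send a point of $D\setminus W^s_{loc}(\sigma)$ to the $\zeta$-coordinate of its exit point. It takes values in the cylinder $\{|u|^2=r^2+\rho^2,\ \rho>0\}$.

The planes $TD\oplus\RR Y$ and their iterates lie in $\cC_b$. In these planes the $\zeta$-components solve a linear equation with matrix close to $DX(\sigma)|_{E^{cu}}$. So in a crossing of duration $t$ the area of each parallelogram is multiplied by at least $e^{(a(\sigma)+\lambda^u(\sigma)-\eps)t}$, where $\eps$ is as small as we wish. The final height is at most $3re^{(a(\sigma)+\eps)t}$. Taking $Y$ as one side of the parallelogram, and using the choice of $\theta'$, we get
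$$m(D\Pi)\geq c\,(\rho\circ\Pi)^{\theta'}.$$

The function $\rho\circ\Pi$ tends to $0$ at $W^s_{loc}(\sigma)$, and is uniformly bounded below on $\partial D$. So $\Pi$ is a proper local diffeomorphism over $\{0<\rho<\rho_2\}$ for a small uniform $\rho_2$. It is injective there by item 1, since the secants of $D$ lie in $\cC_{\sqrt b}$.

We may assume that $|\Delta^{out}|<r/10$, since otherwise the estimate is trivial. Join the two exit values of $\zeta$ by a path in the cylinder, parametrized by $[0,1]$, with $\rho$ affine and speed $O(|\Delta^{out}|)$. Its lift by $\Pi$ joins the two initial points. Along the path $\rho\geq(1-t)\rho_p$. Therefore
$$|\Delta^{in}|\leq C_1|\Delta^{out}|\int_0^1\big((1-t)\rho_p\big)^{-\theta'}dt=\frac{C_1}{1-\theta'}\,\rho_p^{-\theta'}|\Delta^{out}|.\qedhere$$
\end{proof}

\section{Proof of the main theorem}

We show that orbits near $C$ separate. We then use this to continue each of them from one field to another.

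\subsection{Tracking}

Extend $\cN^s\oplus\cN^u$ continuously to a neighborhood of $C\setminus\Sing(X)$. At boundary points, keep $\cN^s$ tangent to $\dM$ near $B^u$, and $\cN^u$ tangent to $\dM$ near $B^s$. Let $\Gamma_A=\{|e^s|\leq A|e^u|\}\subset\cN$. Fix $A\geq2$ so that $\psi_t(\Gamma_1)\subset\Gamma_{A/2}$ over $C$ for $t\geq0$, and likewise for $-X$.

By Lemma \ref{l.gap}, for $b$ large and $r$ small we have, on $\Sigma^{in}$ and $\Sigma^{out}$ near $C$ and with room to spare,
\begin{equation}\label{e.cones}
\Gamma_A\subset\cC_{b^{1/4}},\qquad\cC_{1/b}\subset\Gamma_{1/(2A)}.
\end{equation}
We require the same for $-X$ at the positive singularities.

Next we choose sections. Cover $C$ by finitely many open sets carrying smooth functions $f_i$ that increase along the regular orbits of $C$. On the balls around the singularities use only $\pm\Phi$. With a partition of unity $\beta_i$, let
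$$S(x)=\Big\{y\text{ near }x:\ \sum\beta_i(x)\big(f_i(y)-f_i(x)\big)=0\Big\}.$$
Near the singularities these sections are the levels of $\Phi$.

We now choose, each small with respect to the previous ones, a height $\rho_1\ll r$, numbers $\delta_0$ and $\eps_0$, a compact neighborhood $U$ of $C$, and a convex neighborhood $\cV$ of $X$. The \emph{core} is the complement of the collar $\{\rho<\rho_1\}$.

Let $x(t)$ be a regular orbit of $Y\in\cV$ contained in $U$. By Lemma \ref{l.gap}, it comes closer than $\delta_0$ to a singularity only during a long crossing, or during a half-infinite arc between $\Sigma^{in}$ or $\Sigma^{out}$ and the singularity. We call the corresponding open time intervals \emph{deep}, and all other times \emph{ordinary}. Each deep crossing has one end in the core. By \eqref{e.rho}, every interior orbit in $U$ meets the core.

An orbit $y$ of $Z\in\cV$ \emph{tracks} $x$ on an interval $I$ if it stays $2\eps_0$-close to $x$ after an increasing change of time that preserves infinite ends. We write $y_t$ for its corresponding point on $S(x(t))$. In a deep interval this is the point with the same value of $\Phi$. The point $y_t$ moves strictly forward with $t$.

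We call $I$ \emph{admissible} if its finite ends are ordinary, each deep crossing of a negative singularity in $I$ is followed in $I$ by a visit to the core, and each deep crossing of a positive singularity in $I$ is preceded in $I$ by one. By \eqref{e.rho}, $\RR$ is admissible. We need two compactness properties.

\begin{itemize}
\item[(C1)] \emph{On an admissible interval, a deep crossing of $x$ has bounded duration if and only if the corresponding crossing of $y$ does.} Indeed, after a negative singularity both orbits stay near $B^u$ until they reach a height close to $\rho_1$. By \eqref{e.rho} and the boundedness of $a$, this stay is bounded exactly when the exit height of either orbit is bounded below.

Consequently, a limit of pairs that are $\eps_0$-close on admissible intervals is a tracking pair. If one limit orbit falls into a singularity within the limit interval, so does the other.

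\item[(C2)] \emph{If $Y,Z$ are close enough to $X$, and $y_t$ is close enough to $x(t)$ at ordinary times, then they are close at all times.} Indeed, two sequences of crossings whose ends have the same limits converge to the same segment, possibly broken at $\sigma$, and $\Phi$ is injective on it. The same holds for half-infinite arcs.
\end{itemize}

\begin{lemm}\label{l.sep}
Let $y,y'$ be orbits of $Z\in\cV$ that track $x$ on an interval $I$ starting at the ordinary time $0$. At ordinary times regard $e(t)=y'_t-y_t$ as a vector of $\cN_{x(t)}$. If $0\neq e(0)\in\Gamma_1$, then $e(t)\in\Gamma_A\setminus\{0\}$ at all ordinary $t\in I$, and $I$ is bounded.

In particular, at most one orbit of $Z$ tracks $x$ on $\RR$, and its points $y_t$ are uniquely determined.
\end{lemm}

\begin{proof}
Let $W(t)=v(y_t)\exp(\int g_Z)\,|e(t)|$, the integral being taken along $y$ from $y_0$ to $y_t$.

By domination and Lemma \ref{l.weight}, there is $T_0$ such that over $C$, for $t\in[T_0,2T_0]$, the weighted cocycle sends $\Gamma_A$ into $\Gamma_{1/2}$ and expands its vectors by a factor $4$. For $t\leq2T_0$ this cocycle and its inverse are bounded. None of these constants depends on $\delta_0$.

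At ordinary times we are at distance at least $\delta_0$ from the singularities. So, for $\eps_0$, $U$ and $\cV$ small, the derivatives of the holonomies over times at most $2T_0$ are close to $\psi_t$. Hence, on an ordinary interval of length $t$ that starts with $e\in\Gamma_1$, the vector $e$ stays in $\Gamma_A$ and $W$ is multiplied by at least $c_1e^{\kappa_1t}$. The constants $c_1,\kappa_1>0$ do not depend on $\delta_0$.

By \eqref{e.cones} and Lemma \ref{l.cross}, a deep crossing takes $\Gamma_A$ into $\Gamma_1$. At a negative singularity, item 2 shows that it multiplies $W$ by at least $c\rho_p^{\theta'-\theta_\sigma}$, where $p$ is the crossing of $y$. At a positive singularity, item 1 for $-X$ gives the factor $ce^{\kappa T_p}$. For $\delta_0$ small both factors exceed $2/c_1$. This proves the cone statement.

Suppose that $I=[0,\infty)$. There are three cases.
\begin{itemize}
\item The orbit $x$ is in the core at arbitrarily large ordinary times. At those times $W$ tends to infinity, although it is bounded by item 2 of Lemma \ref{l.weight}.
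\item The orbit $x$ converges to a singularity $\sigma$. Then $y$ and $y'$ lie in $W^s_{loc}(\sigma)$ at the last ordinary time. By \eqref{e.cones}, the secants of this manifold in the section are outside $\Gamma_A$.
\item Otherwise, by (B2), $x$ eventually stays near a regular piece. There the vectors of $\Gamma_A$ grow exponentially.
\end{itemize}
Each case is contradictory. Uniqueness follows, because a nonzero vector lies in the cone $\Gamma_1$ of $X$ or in that of $-X$.
\end{proof}

\begin{lemm}\label{l.exist}
Let $\eps>0$. If $Y,Z$ are close enough to $X$, every regular orbit $x$ of $Y$ in $U$ is tracked on $\RR$ by an orbit $y$ of $Z$ with $y_t$ $\eps$-close to $x(t)$ for all $t$. Moreover $y$ lies in $\dM$ if and only if $x$ does.
\end{lemm}

\begin{proof}
Assume that $\eps<\eps_0/2$. Let $I=[t_0,t_1]$ be admissible. A \emph{solution} is an orbit that tracks $x$ on $I$, with $y_t$ $\eps_0$-close to $x(t)$, and satisfies two end conditions. The point $y_{t_1}$ lies in the disc of $S(x(t_1))$ through $x(t_1)$ with direction $\cN^s$. If a half-infinite deep interval starts at $t_1$, we use $W^s_{loc}(\sigma,Z)\cap S(x(t_1))$ instead. The condition at $t_0$ is the analogous one, with $\cN^u$ and $W^u_{loc}$.

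\emph{For $Y,Z$ close to $X$, independently of $x$ and $I$, every solution is $\eps$-close to $x$.} Otherwise, by (C2), there are solutions for fields tending to $X$ whose distance to $x$ at the ordinary time $0$ is bounded below. By (C1), a limit is a tracking pair $x,y$ of $X$ with $e(0)=y_0-x(0)\neq0$. Up to reversing time, $e(0)\in\Gamma_1$. By Lemma \ref{l.sep} the limit interval has a finite right end, where $e\in\Gamma_A\setminus\{0\}$. This contradicts the end condition.

Let $x$ be interior, and consider the set of $\tau\in[0,1]$ for which $(1-\tau)Y+\tau Z$ has a solution. It contains $0$. It is closed, by (C1) and the bound just proved.

It is also open. The two end discs have dimensions $d-1-k$ and $k$. The first is tangent to $\Gamma_1$, so by Lemma \ref{l.sep} its image under the holonomy along a solution is tangent to $\Gamma_A$. This image is therefore transverse to the second disc, and the intersection persists. So $Z$ has a solution.

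If $x$ lies in $\dM$, say near $B^u$, we argue in the same way inside $\dM$. The final disc lies in $\dM$ and has dimension $k$. The initial disc is the boundary part of the disc with direction $\cN^u$, or a section of $W^u_{loc}(\sigma)$. It has the complementary dimension $d-2-k$.

Finally, exhaust the ordinary times of $x$ by admissible intervals and take a limit of solutions. If $x$ is interior it meets the core, so $y$ is interior.
\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{t.main}]
Section \ref{s.nec} shows that a chain stable field is relatively hyperbolic. By Lemma \ref{l.H1}, the critical elements are dense in $\cR$ for it and for all nearby fields. So $\Omega=\cR$ for these fields, which gives $\Omega$-stability.

Conversely, let $X$ be relatively hyperbolic and let $C$ be a mixed class. For $Y,Z$ near $X$, define $h_{YZ}$ on the maximal invariant set of $Y$ in $U$ by
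$$h_{YZ}(x(t))=y_t,\qquad h_{YZ}(\sigma)=\sigma,$$
with $y$ given by Lemma \ref{l.exist}. By Lemma \ref{l.sep} this map is well defined. It is close to the identity and preserves the boundary and the interior. It sends oriented orbits onto oriented orbits, and is injective on short orbit arcs.

The map is continuous at regular points: by (C1), a limit of tracking orbits tracks the limit orbit, and so is the unique one that does. If $x_n\to\sigma$, the deep intervals containing $x_n$ become arbitrarily long, and by (C1) so do those of the images. Since $\Phi(h_{YZ}(x_n))=\Phi(x_n)\to0$, the images tend to $\sigma$.

Now consider only orbits in a fixed compact subset of the interior of $U$, so that their images lie in $U$. Tracking is a symmetric relation. By uniqueness, $h_{ZY}\circ h_{YZ}$ therefore sends each orbit to itself. If two points have the same image, their orbits track the same orbit of $Z$. By Lemma \ref{l.sep} they run along the same short arcs at corresponding times. Since $h_{YZ}$ is injective on such arcs, the two points are equal. So $h_{YZ}$ is an equivalence onto its image.

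The other classes are hyperbolic, and the classical stability of hyperbolic sets gives them neighborhoods and maps with the same properties. For a piece, one applies it in $\dM$ and uses that the piece is locally maximal in $M$.

The classes are the connected components of $\cR(X)$ \cite{Co}. We can thus split $\cR(X)$ into finitely many disjoint compact invariant sets $R_i$, each in the interior of one of these neighborhoods. For $Z$ near $X$, the set $\cR(Z)$ splits into sets $R_i(Z)$ lying in small disjoint neighborhoods of the $R_i$.

The flow restricted to each of these sets is chain recurrent, and equivalences preserve this property. Hence $h_{XZ}(R_i)\subset R_i(Z)$ and $h_{ZX}(R_i(Z))\subset R_i$. As $h_{XZ}\circ h_{ZX}$ sends each orbit onto itself, $h_{XZ}(R_i)=R_i(Z)$. Together these maps form the required equivalence.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c.1} and \ref{c.2}]
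A topological equivalence of $M$ preserves $\dM$ and the chain recurrent set. This gives Corollary \ref{c.1}.

Let $d=3$ and let $\sigma<\La$ be as in (H3). Since $\La$ attracts an orbit outside it, $k\geq1$. So $a(\nu)$ is the only positive exponent of $\nu$. The second term in (H3) is then $1$, and (H3) holds automatically.
\end{proof}

\end{document}
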